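# Improved Upper Bound on Rates of List-Decodable Codes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R_L(\tau)$ be the largest asymptotic rate of a $q$-ary code having at most $L$ codewords in every Hamming ball of relative radius $\tau$. By combining constraints on multiply constant-composition subcodes with the linear programming bound, we improve Blinovsky's upper bound on $R_L(\tau)$ for every $q$, every $L$, and every rate strictly between $0$ and $1$. When $\tau$ lies $\varepsilon$ below the zero-rate threshold, we lower the bound from $O(\varepsilon)$ to $O(\varepsilon^2\log(1/\varepsilon))$, which is optimal up to the logarithm. To our knowledge, this is the first improvement for binary codes with even $L\ge4$, and for nonbinary codes with any $L\ge 2$.

## I. Introduction

Fix integers $q\ge2$ and $L\ge1$, and let $\mathcal F=\{0,1,\dots,q-1\}$. A *code* of length $n$ is a subset of $\mathcal F^n$. It is *$(\tau,L)$-list-decodable* if no Hamming ball of radius $\tau n$ contains more than $L$ codewords. We write $A_L(n,\tau)$ for the largest size of such a code and put
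$$R_L(\tau)=\limsup_{n\to\infty}\frac1n\log_q A_L(n,\tau).$$
Finding $R_L(\tau)$ is the basic combinatorial problem of list decoding. For $L=1$ it is the classical problem on codes of relative distance $2\tau$.

Put $m=L+1$ and $\theta=1-1/q$. For $c\in\mathcal F^m$, let $f(c)$ be the fraction of entries of $c$ that differ from a chosen most frequent symbol of $c$. For $P\in\mathbb R^q$, define
$$G(P)=\sum_{c\in\mathcal F^m}f(c)P(c_1)\cdots P(c_m).\tag{1}$$
Let $P_\lambda=(1-\lambda,\frac{\lambda}{q-1},\dots,\frac{\lambda}{q-1})$, let $g(\lambda)=G(P_\lambda)$, and let $h_q(\lambda)$ be the entropy of $P_\lambda$ in base $q$. On $[0,\theta]$, the function $g$ increases from $0$ to the *zero-rate threshold* $\tau_L=g(\theta)$.

In 1986, Blinovsky [4] extended the Elias bound to list decoding of binary codes. His bound is
$$R_L(g(\lambda))\le 1-h_q(\lambda),\qquad 0<\lambda\le\theta.\tag{2}$$
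The nonbinary case is treated in [5], and a complete proof was given by Resch, Yuan, and Zhang [10]. Near the threshold, (2) gives only $R_L(\tau_L-\varepsilon)=O(\varepsilon)$, whereas random coding gives a lower bound of order $\varepsilon^2$.

For $L=1$, linear programming does better than (2) [8], and the bounds of [8] were improved again in 2026 (see [3]). In 2000, Ashikhmin, Barg, and Litsyn [2] improved (2) for $q=L=2$. In 2016, Polyanskiy [9] improved it for $q=2$, odd $L\ge3$, and rates below a threshold depending on $L$. He deduced that the binary curve $R_L$ has slope zero at $\tau_L$ for odd $L$. To our knowledge, (2) has remained the best bound for $q=2$ and even $L\ge4$, and for $q\ge3$ and $L\ge2$. In these cases even the slope at $\tau_L$ was unknown.

In this paper, we prove for all $q$ and $L$ that
$$R_L(g(\lambda))<1-h_q(\lambda)\qquad(0<\lambda<\theta)\tag{3}$$
and that
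$$R_L(\tau_L-\varepsilon)=O\big(\varepsilon^2\log(1/\varepsilon)\big).\tag{4}$$
Thus Blinovsky's bound is never tight, and the slope at $\tau_L$ is always zero.

The key idea comes from Kim and Toan [7]. They observed that the codewords at prescribed distances from a few fixed codewords form a multiply constant-weight code, and they added upper bounds on such codes to Schrijver's semidefinite program. We prove constraints of the same kind for list-decodable codes and impose them before each application of the linear programming bound. Linear programming alone produces close pairs of codewords, but it does not control how different pairs interact. The constraints force the pairs to be nearly independent, and nearly independent close pairs fit into a small ball.

The Ramsey argument that we use is Blinovsky's. Combining it with linear programming was the idea of [9], which builds on [2]. Quantitative forms of the Plotkin argument related to our Theorem 4 appear in [1] and [11].

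## II. Upper Bounds on Constant-Composition Codes

In this section, we show that a list-decodable code of constant composition contains a large subcode with no strongly correlated pair.

### A. Multiply Constant-Composition Codes

Let $e_a$ $(a\in\mathcal F)$ be the unit vectors of $\mathbb R^q$, and let $\mathbb R^q_0$ be the space of vectors with sum zero. The Euclidean norm is $|\cdot|$ and the $\ell_1$-norm is $\|\cdot\|_1$.

The symbol $\mathbb E$ denotes the average over the coordinates $j\in\{1,\dots,n\}$. For a vector-valued function $F$ of $j$, put $\|F\|=(\mathbb E|F|^2)^{1/2}$. If $\Pi$ is a partition of the coordinates, then $\mathbb E[F\mid\Pi]$ is obtained by averaging $F$ over each cell.

The *type* of the words $x_1,\dots,x_r$ is the distribution of their columns, namely
$$\mathbb E\,\big[e_{x_1(j)}\otimes\cdots\otimes e_{x_r(j)}\big].$$
The type of a single word is its *composition*.

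For a partition $\Pi=\{J_1,\dots,J_t\}$, let $T_L(\Pi,\{P^{(i)}\},\tau)$ be the largest size of a $(\tau,L)$-list-decodable code all of whose words have composition $P^{(i)}$ on $J_i$ for each $i$. For $q=2$ and $L=1$, this is the function $T$ of [7].

Any $r$ words determine a partition with at most $q^r$ cells, in which two coordinates share a cell when their columns are equal. The codewords having a prescribed joint type with these words have a prescribed composition on each cell. Their number is therefore bounded by a value of $T_L$.

### B. Blinovsky's Method

We need the following properties of $G$. They are proved in the appendix. Let $Q_\lambda=-\nabla^2G(P_\lambda)$.

**Proposition 1.**

(i) For $0<\lambda\le\theta$, the form $Q_\lambda$ is positive definite on $\mathbb R^q_0$.

(ii) The function $g$ is strictly increasing and strictly concave on $[0,\theta]$, and $g'(\theta)=0$.

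(iii) For each compact interval $I\subset(0,\theta]$, there is $a>0$ such that, for all $\lambda\in I$ and all distributions $M$ on $\mathcal F$,
$$G(M)\le g(\lambda)+\nabla G(P_\lambda)\cdot(M-P_\lambda)-a|M-P_\lambda|^2.\tag{5}$$

A *rule* $\varphi$ assigns a distribution $\varphi_c$ on $\mathcal F$ to each column $c\in\mathcal F^m$. For a real function $\pi$ on $\mathcal F^m$, put
$$d_i(\pi,\varphi)=\sum_c\pi(c)\big(1-\varphi_c(c_i)\big),\qquad 1\le i\le m.$$
Replacing $\pi$ by $\pi'$ changes $d_i$ by at most $\|\pi-\pi'\|_1$.

The *plurality rule* $\varphi^0$ is uniform on the most frequent symbols of each column. For every $\pi$ and every distribution $M$, it satisfies
$$\frac1m\sum_{i=1}^m d_i(\pi,\varphi^0)=\sum_c\pi(c)f(c),\qquad d_i(M^{\otimes m},\varphi^0)=G(M).\tag{6}$$
The second identity follows from the first by symmetry.

**Lemma 2.** If $x_1,\dots,x_m$ have type $\pi$ and $\varphi$ is a rule, then some word is within distance $n\,d_i(\pi,\varphi)+q^m$ of $x_i$ for every $i$.

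*Proof.* For each $c$, divide the $n\pi(c)$ coordinates with column $c$ into parts indexed by $u\in\mathcal F$, with sizes within $1$ of $n\pi(c)\varphi_c(u)$. Write the symbol $u$ on the part indexed by $u$. ∎

**Lemma 3.** Given $r,s\ge1$, $\eta>0$, and a finite alphabet, there is an integer $U$ with the following property. Every sequence of $U$ words of equal length has a subsequence of length $rs$ in which, for each $r'\le r$, the types of all increasing $r'$-tuples are within $\eta$ of one another in $\ell_1$-norm.

Divide this subsequence into consecutive blocks $B_1,\dots,B_r$ of size $s$, and let $M_i(j)$ be the average of $e_{x(j)}$ over $x\in B_i$. Then every $r$-tuple in $B_1\times\cdots\times B_r$ has type within $\eta$ of $\mathbb E[M_1\otimes\cdots\otimes M_r]$.

*Proof.* Cover the possible types by finitely many sets of diameter at most $\eta$, and apply Ramsey's theorem for $r'=1,\dots,r$ in turn. The last assertion holds because $\mathbb E[M_1\otimes\cdots\otimes M_r]$ is the average of the types of the tuples in $B_1\times\cdots\times B_r$. ∎

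### C. New Constraints for List-Decodable Codes

The following notation is used in the rest of this section.

- $I\subset(0,\theta]$ is a compact interval, and $a$ is the constant in (5).
- $\lambda\in I$, $P=P_\lambda$, $Q=Q_\lambda$, and $k=\lfloor m/2\rfloor$.
- $0<\varepsilon\le\varepsilon_0$, $\tau=g(\lambda)-\varepsilon$, and $\gamma=2\varepsilon/a$.
- The small constant $\varepsilon_0$ and all constants implied by $O(\cdot)$ depend only on $q$, $L$, and $I$. The meaning of "large $n$" may also depend on $\varepsilon$.
- $\mathcal C$ is a $(\tau,L)$-list-decodable code of length $n$ whose words all have composition $P$. For $x\in\mathcal C$, we write $\hat x(j)=e_{x(j)}-P$.

**Theorem 4.** There is an integer $T=T(\varepsilon)$ such that the following holds for large $n$. If
$$\sum_i\frac{|J_i|}{n}P^{(i)}=P\qquad\text{and}\qquad\sum_i\frac{|J_i|}{n}|P^{(i)}-P|^2\ge\gamma,$$
then $T_L(\Pi,\{P^{(i)}\},\tau)<T$.

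*Proof.* Choose $s$ and $\eta$ so that $\eta+m\sqrt{q(2/s+4\eta)}\le\varepsilon/2$. Let $T$ be the integer given by Lemma 3 for $r=m$. Suppose that the code has $T$ words, and take the blocks and the functions $M_i$ from that lemma.

Any two distinct words of the subsequence agree in a fraction of the coordinates that is within $\eta$ of a common value $\rho$. Hence
$$\|M_i-M_1\|^2\le 2(1/s+\rho+\eta)-2(\rho-\eta)=2/s+4\eta .$$
Take one word from each block, and let $\pi$ be their type. Then
$$\big\|\pi-\mathbb E[M_1^{\otimes m}]\big\|_1\le\eta+\sum_i\mathbb E\|M_i-M_1\|_1\le\varepsilon/2.$$

The average of $M_1$ over the cell $J_i$ is $P^{(i)}$. So $\mathbb EM_1=P$, and Jensen's inequality gives $\|M_1-P\|^2\ge\gamma$. By (5) and (6), for every $i$,
$$d_i(\pi,\varphi^0)\le\mathbb E\,G(M_1)+\varepsilon/2\le g(\lambda)-a\gamma+\varepsilon/2=\tau-\varepsilon/2.$$
For large $n$, Lemma 2 now places $m$ codewords in a ball of radius $\tau n$, a contradiction. ∎

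Call $x\in\mathcal C$ *balanced* for $\Pi$ if $\|\mathbb E[\hat x\mid\Pi]\|^2<\gamma$.

**Corollary 5.** For large $n$, if $\Pi$ has at most $t$ cells, then at most $T(n+1)^{qt}$ codewords are not balanced for $\Pi$.

*Proof.* There are at most $(n+1)^{qt}$ choices for the compositions on the cells. Apply Theorem 4 to each choice that is not balanced. ∎

### D. Nearly Independent Pairs

For $x,y\in\mathcal C$, put $D(x,y)=\mathbb E[\hat x\otimes\hat y]$. This matrix is the type of $(x,y)$ minus $P\otimes P$, and its row and column sums are zero. The *correlation* of $x$ and $y$ is
$$\langle Q,D(x,y)\rangle=\mathbb E[\hat x^{\mathsf T}Q\hat y].$$
A subcode is *$\beta$-separated* if any two distinct words in it have correlation at most $\beta$.

For a $q\times q$ matrix $D$, let $D_{i,i'}$ be the tensor with $D$ in the positions $i,i'$ and $P$ in every other position.

**Lemma 6.** There is an integer $b=b(\varepsilon)$ such that the following holds for large $n$. Let $\beta>0$, and suppose that $\mathcal C$ has no $\beta$-separated subcode of size at least $|\mathcal C|/n^b$. Then there are $m$ distinct codewords whose type $\pi$ satisfies
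$$\|\pi-\pi_0\|_1=O(\varepsilon),\qquad \pi_0=P^{\otimes m}+\sum_{i=1}^kD_{2i-1,2i}.\tag{7}$$
Here $D$ has zero row and column sums, $|D|=O(\sqrt\varepsilon)$, and $\langle Q,D\rangle>\beta$.

*Proof.* Let $r=\lceil m/2\rceil$, $s=\lceil1/\varepsilon\rceil$, and $\eta=\varepsilon$. Let $U$ be given by Lemma 3 for the alphabet $\mathcal F^2$. Put
$$b=q^{2U}+1,\qquad H=T(n+1)^{q^{2U}}.$$
A single word is a $\beta$-separated subcode, so the hypothesis implies $|\mathcal C|>n^b$.

*Step 1: Choosing the pairs.* We choose distinct codewords $x_1,y_1,\dots,x_U,y_U$. Let $\Pi_u$ be the partition determined by the first $u-1$ pairs, and let $\Pi_u^x$ be its refinement by a word $x$. We require that

- $x_u$ is balanced for $\Pi_u$;
- $y_u$ is balanced for $\Pi_u^{x_u}$;
- $x_u$ and $y_u$ have correlation greater than $\beta$.

Suppose that $u-1$ pairs have been chosen. Delete them from $\mathcal C$, together with all words that are not balanced for $\Pi_u$. By Corollary 5, this removes at most $H+2U$ words.

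Join two remaining words $x,y$ if $y$ is not balanced for $\Pi_u^x$ or $x$ is not balanced for $\Pi_u^y$. By Corollary 5 again, this graph has average degree at most $2H$. For large $n$, it therefore has an independent set of size at least
$$\frac{|\mathcal C|-H-2U}{2H+1}\ge\frac{|\mathcal C|}{n^b}.$$
By hypothesis, this set contains two words with correlation greater than $\beta$. We take them as $x_u,y_u$.

*Step 2: Averages of pairs.* Put
$$W_u=e_{x_u(j)}\otimes e_{y_u(j)}-P\otimes P=\hat x_u\otimes P+e_{x_u(j)}\otimes\hat y_u.$$
The function $e_{x_u(j)}$ is constant on the cells of $\Pi_u^{x_u}$. So the two balance conditions give
$$\|\mathbb E[W_u\mid\Pi_u]\|\le2\sqrt\gamma.$$

The function $W_u$ is constant on the cells of $\Pi_{u+1}$. Hence the differences $W_u-\mathbb E[W_u\mid\Pi_u]$ are pairwise orthogonal, and each has norm at most $1$. It follows that, for any set $B$ of $s$ indices, the average $W_B$ of the $W_u$ with $u\in B$ satisfies
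$$\|W_B\|\le2\sqrt\gamma+1/\sqrt s=O(\sqrt\varepsilon).\tag{8}$$

*Step 3: The joint type.* Regard each pair as a word over $\mathcal F^2$, and take blocks $B_1,\dots,B_r$ from Lemma 3. Choose one pair from each block. The type of these $2r$ words is within $\varepsilon$ of
$$\mathbb E\Big[\bigotimes_{i=1}^r\big(P\otimes P+W_{B_i}\big)\Big].$$
Expand this product. The functions $W_{B_i}$ are bounded, so (8) and the Cauchy–Schwarz inequality show that each term with at least two factors $W_{B_i}$ has norm $O(\varepsilon)$.

Let $D=\mathbb EW_u=D(x_u,y_u)$ for one of the chosen pairs. Then $|D|\le2\sqrt\gamma$ and $\langle Q,D\rangle>\beta$. The case $r'=1$ of Lemma 3 gives $\|\mathbb EW_{B_i}-D\|_1\le\varepsilon$ for every $i$. So the type of the $2r$ words is
$$P^{\otimes2r}+\sum_{i=1}^rD_{2i-1,2i}+O(\varepsilon).$$
If $m$ is even, this is (7). If $m$ is odd, discard the last word. The last summand then disappears, since $D$ has zero row sums, and we again obtain (7). ∎

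### E. Improved Bound for Constant-Composition Codes

We next find one ball containing the words of Lemma 6. Their average distance from the plurality word is small, but we need every one of the $m$ distances to be small.

**Lemma 7.** Suppose that $(q,L)\ne(2,2)$. There is $\kappa=\kappa(q,L)>0$ such that, for $\pi$ and $D$ as in Lemma 6, some rule $\varphi$ satisfies
$$d_i(\pi,\varphi)\le g(\lambda)-\kappa\langle Q,D\rangle+O(\varepsilon),\qquad 1\le i\le m.$$

*Proof.* Since $f$ is symmetric, (1) gives
$$Q_{uv}=-m(m-1)\sum_{c_3,\dots,c_m}f(u,v,c_3,\dots,c_m)P(c_3)\cdots P(c_m).$$
Hence, by (6),
$$\frac1m\sum_id_i(\pi_0,\varphi^0)=g(\lambda)-\frac{k}{m(m-1)}\langle Q,D\rangle.\tag{9}$$

*Case 1: $m$ is even or $q\ge3$.* By (7) and (9), it suffices to make the numbers $d_i(\pi,\varphi^0)$ equal without changing their sum. Since $\|\pi-P^{\otimes m}\|_1=O(\sqrt\varepsilon)$, they differ from their average by $O(\sqrt\varepsilon)$.

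For disjoint $k$-subsets $S,S'$ of $\{1,\dots,m\}$, consider the column $c$ with $0$ on $S$, with $1$ on $S'$, and with $2$ in the remaining position if $m$ is odd. The distribution $\varphi^0_c$ gives probability at least $1/3$ to each of $0$ and $1$. Moving probability $t$ from $0$ to $1$ adds
$$t\,\pi(c)(\mathbf 1_S-\mathbf 1_{S'})$$
to the vector $(d_1,\dots,d_m)$. Either sign of $t$ is allowed, provided that $|t|\le1/3$.

The vectors $\mathbf 1_S-\mathbf 1_{S'}$ span the space of vectors with sum zero. Indeed, exchanging $i\in S$ with $i'\in S'$ changes such a vector by $2(\mathbf 1_{\{i'\}}-\mathbf 1_{\{i\}})$. Also, $\pi(c)\ge\frac12(\min_uP(u))^m$ when $\varepsilon_0$ is small. Thus moves with $t=O(\sqrt\varepsilon)$ make all the $d_i$ equal.

*Case 2: $q=2$ and $m=2k+1$ with $k\ge2$.* Here
$$D=\rho\,(e_1-e_0)\otimes(e_1-e_0),\qquad\langle Q,D\rangle=-g''(\lambda)\rho,$$
with $0<\rho=O(\sqrt\varepsilon)$. By (7), it is enough to work with $\pi_0$.

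Let $S$ be the number of ones among the first $2k$ entries of a column, and let $F(S)=\min(S,2k-S)/(2k)$. The second difference $F(S+2)-2F(S+1)+F(S)$ equals $-1/k$ at $S=k-1$ and vanishes elsewhere. Put
$$p=\binom{2k-2}{k-1}\big(\lambda(1-\lambda)\big)^{k-1}.$$

The symmetries of $\pi_0$ act transitively on the first $2k$ positions. So, for $i\le2k$,
$$d_i(\pi_0,\varphi^0)=\sum_c\pi_0(c)F(S)=g(\lambda)-p\rho.$$
For $\rho=0$, the first equality says that $g(\lambda)$ is the mean of $F$ under the binomial distribution with parameters $2k,\lambda$. Differentiating twice gives $g''(\lambda)=-2(2k-1)p$. Now (9) yields
$$d_m(\pi_0,\varphi^0)=g(\lambda)+p\rho.$$

Consider the columns with $S=k\pm1$ whose last entry is the minority symbol among the first $2k$ entries. Let $\omega$ be their total $\pi_0$-mass. It is bounded below by a positive constant when $\varepsilon_0$ is small. On these columns, change the rule so that it outputs the last entry with probability $t$.

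This lowers $d_m$ by $t\omega$ and raises each other $d_i$ by $t\omega/k$. Take $t\omega=2kp\rho/(k+1)$, so that $t=O(\sqrt\varepsilon)\le1$. The new rule satisfies, for every $i$,
$$d_i(\pi_0,\varphi)=g(\lambda)-\frac{k-1}{k+1}\,p\rho=g(\lambda)-\frac{k-1}{2(k+1)(2k-1)}\langle Q,D\rangle.$$
The coefficient is positive because $k\ge2$. ∎

**Example 8.** Let $q=2$, $L=4$, and $\lambda=1/2$, so that $\tau_L=5/16$. The five words consist of two pairs and one further word. Under $\pi_0$, the majority word is at relative distance $5/16-\rho/2$ from the four paired words and $5/16+\rho/2$ from the fifth. The modified rule makes all five distances equal to $5/16-\rho/6$.

**Theorem 9.** Suppose that $(q,L)\ne(2,2)$. There is $K=K(q,L,I)$ such that, for large $n$, the code $\mathcal C$ has a $K\varepsilon$-separated subcode of size at least $|\mathcal C|/n^{b}$.

*Proof.* Otherwise, Lemmas 6 and 7 with $\beta=K\varepsilon$ give $m$ codewords and a rule with
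$$d_i\le g(\lambda)-\kappa K\varepsilon+O(\varepsilon)\qquad\text{for all }i.$$
The implied constant does not depend on $K$. For a suitable $K$, the right side is therefore at most $\tau-\varepsilon$. For large $n$, Lemma 2 places the $m$ codewords in a ball of radius $\tau n$, a contradiction. ∎

The excluded case, which is the one studied in [2], has a direct treatment.

**Proposition 10.** If $q=L=2$ and $n\ge1/\varepsilon$, then $\mathcal C$ has a $4\varepsilon$-separated subcode of size at least $\sqrt{|\mathcal C|}-1$.

*Proof.* Join two codewords if their distance is at most $2\tau n-2$. Suppose that three codewords form a triangle. Let $a_1\ge a_2\ge a_3$ be their distances from their majority word, so that their pairwise distances are the sums $a_i+a_{i'}$. If $a_1>\tau n$, move the majority word $\lceil a_1-\tau n\rceil$ steps towards the first codeword. In either case we obtain a word within distance $\tau n$ of all three, which is impossible.

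The graph is thus triangle-free, and so it has an independent set of size at least $\sqrt{|\mathcal C|}-1$. Here $g(\lambda)=\lambda(1-\lambda)$, and two words at distance $d$ have correlation $2g(\lambda)-d/n$. Within the independent set, this is less than $2\varepsilon+2/n\le4\varepsilon$. ∎

## III. Upper Bounds on $R_L(\tau)$

### A. The Linear Programming Bound

We use the linear programming bound for spherical codes, due to Kabatiansky and Levenshtein [6].

**Theorem 11** ([6]). Fix $0<t<1$, and put $u=\dfrac{1-\sqrt{1-t^2}}{2\sqrt{1-t^2}}$. As $N\to\infty$, a set of unit vectors in $\mathbb R^N$ with pairwise inner products at most $t$ has size at most
$$\exp\big(N[(1+u)\ln(1+u)-u\ln u+o(1)]\big).$$

As $t\to0$, we have $u=O(t^2)$, and so $(1+u)\ln(1+u)-u\ln u=O(t^2\log(1/t))$.

### B. Improved Blinovsky Bound

**Theorem 12.** Let $q\ge2$ and $L\ge1$, and let $I\subset(0,\theta]$ be a compact interval. There are $K',\varepsilon_0>0$ such that, for all rational $\lambda\in I$ and all $0<\varepsilon\le\varepsilon_0$,
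$$R_L\big(g(\lambda)-\varepsilon\big)\le1-h_q(\lambda)+K'\varepsilon^2\log(1/\varepsilon).\tag{10}$$

*Proof.* Put $\tau=g(\lambda)-\varepsilon$, and let $\mathcal C_0$ be a $(\tau,L)$-list-decodable code of length $n$. Shortening in a bounded number of coordinates preserves list-decodability and loses only a bounded factor in size. So we may assume that $nP_\lambda$ is integral.

Average over all translates of $\mathcal C_0$ in $\mathbb Z_q^n$. In some translate, the words of composition $P_\lambda$ form a code $\mathcal C$ with
$$\log_q|\mathcal C_0|\le\log_q|\mathcal C|+n(1-h_q(\lambda))+o(n).$$
By Theorem 9 or Proposition 10, with $K\ge4$, the code $\mathcal C$ has a $K\varepsilon$-separated subcode $\mathcal C_1$ such that
$$\log_q|\mathcal C|\le2\log_q|\mathcal C_1|+o(n).$$

By Proposition 1(i), the formula $\mathbb E[F^{\mathsf T}Q_\lambda F']$ defines an inner product on the space of functions from the coordinates to $\mathbb R^q_0$. This space has dimension $(q-1)n$. All the vectors $\hat x$ with $x\in\mathcal C_1$ have the same squared norm
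$$v=\sum_uP_\lambda(u)\,(e_u-P_\lambda)^{\mathsf T}Q_\lambda(e_u-P_\lambda),$$
which is bounded below by a positive constant on $I$.

After normalization, their pairwise inner products are at most $K\varepsilon/v$. This is less than $1/2$ when $\varepsilon_0$ is small. Theorem 11 gives
$$\log_q|\mathcal C_1|\le O\big(\varepsilon^2\log(1/\varepsilon)\big)\,n+o(n),$$
and (10) follows. ∎

**Corollary 13.** The bounds (3) and (4) hold for all $q\ge2$ and $L\ge1$.

*Proof.* Taking $\lambda=\theta$ in (10) gives (4).

For (3), fix $0<\lambda_0<\theta$ and let $I=[\lambda_0,\theta]$. For rational $\lambda>\lambda_0$ close to $\lambda_0$, put $\varepsilon=g(\lambda)-g(\lambda_0)$. Then $0<\varepsilon=O(\lambda-\lambda_0)$, so (10) gives
$$R_L(g(\lambda_0))\le1-h_q(\lambda_0)-h_q'(\lambda_0)(\lambda-\lambda_0)+o(\lambda-\lambda_0).$$
Since $h_q'(\lambda_0)>0$, the right side is less than $1-h_q(\lambda_0)$ when $\lambda$ is close enough to $\lambda_0$. ∎

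Near the threshold, any bound for ordinary codes can take the place of Theorem 11. Let $R(\delta)$ be the largest asymptotic rate of $q$-ary codes with minimum distance at least $\delta n$.

**Corollary 14.** If $(q,L)\ne(2,2)$, then there is $K''=K''(q,L)$ such that, for all small $\varepsilon>0$,
$$R_L(\tau_L-\varepsilon)\le R(\theta-K''\varepsilon).$$

*Proof.* Take $\lambda=\theta$. By symmetry, $Q_\theta$ is a positive multiple of the Euclidean form on $\mathbb R^q_0$. Hence the correlation of two words at distance $d$ is a fixed positive multiple of $\theta-d/n$. The subcode in Theorem 9 therefore has minimum distance at least $(\theta-K''\varepsilon)n$. As $h_q(\theta)=1$, the passage from $\mathcal C_0$ to this subcode loses no rate. ∎

Table I lists the cases in which (4) changes the known order of the upper bound.

**Table I. New upper bounds for $R_L(\tau_L-\varepsilon)$**

| $q$ | $L$ | lower bound | previous upper bound | new upper bound |
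|---|---|---|---|---|
| $2$ | even, $\ge4$ | $\Omega(\varepsilon^2)$ | $O(\varepsilon)$ | $O(\varepsilon^2\log(1/\varepsilon))$ |
| $\ge3$ | $\ge2$ | $\Omega(\varepsilon^2)$ | $O(\varepsilon)$ | $O(\varepsilon^2\log(1/\varepsilon))$ |

**Remark 15.** The lower bound in the table is the known random coding bound [4], [10]. The average relative distance of $m$ words from any centre is at least the average of $f$ over their columns. For uniformly random words, Hoeffding's inequality shows that the latter average is at most $\tau_L-\varepsilon$ with probability at most $e^{-2\varepsilon^2n}$. Expurgation gives $R_L(\tau_L-\varepsilon)\ge2\varepsilon^2/(L\ln q)$.

The remaining logarithmic gap is the one that is open for ordinary codes. By Corollary 14, a proof that $R(\theta-\varepsilon)=O(\varepsilon^2)$ would close it for every $(q,L)\ne(2,2)$.

**Remark 16.** We have not optimized the constants, and the gain in (3) at a given rate may be very small. We claim no numerical improvement on the bounds of [2], [8], and [9] at rates where they already improve (2).

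## Appendix: Properties of $G$

We prove Proposition 1. The qualitative concavity statements are known [5], [10]. We include a proof because we need their strict forms.

Let $M$ be a distribution on $\mathcal F$, and let $N=(N_u)_{u\in\mathcal F}$ count the symbols in $m-2$ independent samples from $M$. Put
$$\mu(N)=\max_uN_u,\qquad A=\{u:N_u=\mu(N)\},\qquad B=\{u:N_u=\mu(N)-1\}.$$
Then
$$\mu(N+e_u+e_{u'})=\mu(N)+\mathbf 1_A(u)+\mathbf 1_A(u')+\begin{cases}\mathbf 1_B(u),&u=u',\\-\mathbf 1_A(u)\mathbf 1_A(u'),&u\ne u'.\end{cases}$$
Differentiate (1) twice in a direction $v\in\mathbb R^q_0$. The terms that do not depend on both $u$ and $u'$ cancel, and we obtain
$$-v^{\mathsf T}\nabla^2G(M)v=(m-1)\,\mathbb E_N\Big[\sum_{u\in B}v_u^2-\sum_{\substack{u,u'\in A\\u\ne u'}}v_uv_{u'}\Big].\tag{11}$$

### 1) The directions $e_u-e_{u'}$

For $v=e_u-e_{u'}$, the bracket in (11) equals
$$\mathbf 1_B(u)+\mathbf 1_B(u')+2\,\mathbf 1_A(u)\mathbf 1_A(u').$$
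This is nonnegative. It is positive when the samples are divided as equally as possible between $u$ and $u'$. Thus (11) is positive whenever $M(u),M(u')>0$.

By symmetry, replacing two unequal values $M(u),M(u')$ by their average strictly increases $G$. Consequently, $P_\nu$ is the unique maximizer of $G$ among the distributions with $M(0)=1-\nu$, and $P_\theta$ is the unique maximizer among all distributions.

### 2) The direction $(q-1,-1,\dots,-1)$

Let $v$ be this vector, and let $M=P_\lambda$ with $0<\lambda\le\theta$. If $|A|=s$, then
$$-\sum_{\substack{u,u'\in A\\u\ne u'}}v_uv_{u'}=\begin{cases}(s-1)(2q-s),&0\in A,\\-s(s-1),&0\notin A.\end{cases}$$
Let $\alpha_s$ be the probability that $|A|=s$ and $0\in A$. Let $\alpha_s'$ be the probability that $|A|=s$ and $0\notin A$.

If $0\notin A$ and $u\in A$, then exchanging $N_0$ and $N_u$ does not decrease the probability of $N$, because $M(0)\ge M(u)$. So each particular $s$-set containing $0$ is at least as likely to be $A$ as each $s$-set avoiding $0$. Counting the two kinds of sets gives $s\alpha_s'\le(q-s)\alpha_s$.

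Hence the expectation in (11) is at least
$$\mathbb E_N\sum_{u\in B}v_u^2+q\sum_s(s-1)\alpha_s.$$
This is positive, as one sees by dividing the samples as equally as possible between $0$ and $1$. Therefore $g''<0$ on $(0,\theta]$. Symmetry gives $g'(\theta)=0$, and (ii) follows.

### 3) Proof of (i) and (iii)

The form $Q_\lambda$ is invariant under permutations of the nonzero symbols. So the vector $v$ of part 2 is $Q_\lambda$-orthogonal to the subspace $\{w\in\mathbb R^q_0:w_0=0\}$, and on this subspace $Q_\lambda$ is a multiple of the Euclidean form. If the subspace is nonzero, part 1 shows that the multiple is positive. Together with part 2, this proves (i).

Now let $M\ne P_\lambda$ and $\nu=1-M(0)$. By symmetry,
$$\nabla G(P_\lambda)\cdot(M-P_\lambda)=g'(\lambda)(\nu-\lambda).$$
If $\nu\le\theta$, then part 1 and (ii) give
$$G(M)\le g(\nu)\le g(\lambda)+g'(\lambda)(\nu-\lambda),$$
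and at least one inequality is strict. If $\nu>\theta$, then
$$G(M)<g(\theta)\le g(\lambda)+g'(\lambda)(\theta-\lambda)\le g(\lambda)+g'(\lambda)(\nu-\lambda).$$
Thus $G$ lies strictly below its tangent plane at every distribution other than $P_\lambda$.

By (i) and Taylor's theorem, (5) holds for $M$ in a neighbourhood of $P_\lambda$, with the radius and the constant uniform in $\lambda\in I$. Outside this neighbourhood, the strict inequality and compactness give (5), after decreasing $a$ if necessary. ∎
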